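# Semirandom planted cliques and clusters at the square-root scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a cluster of size $k$ in an $n$-vertex weighted graph can be list-recovered exactly when an adversary controls all weights not touching the cluster and changes the remaining weights monotonically. The running time is polynomial for $k\ge\sqrt{n\log\cdots\log n}$, with any fixed number of logarithms, and is $n^{O(\log^* n)}$ for $k=\Omega(\sqrt n)$. For the Feige–Kilian planted clique model, which is a special case, polynomial time was known only for $k\ge n^{1/2+\varepsilon}$. In that model we also locate the sharp threshold for lists of size $O(n/k)$. It is $\sqrt{\tfrac12 n\log_{1/q}n}$, where $q$ is the cut density, both statistically and in polynomial time.

## 1. Introduction

Pirinen and Ames [PA] show that a semidefinite program exactly recovers clusters of size $\Omega(\sqrt n)$ in a dense random weighted graph. Their model requires independent weights and disjoint clusters. In the dense case it also requires that the number of outliers be at most a constant times the smallest cluster size. We ask whether a cluster of this size can be recovered with no assumption on the rest of the graph.

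### The model

Fix $0<q<p\le1$, and let $S$ be a uniformly random $k$-subset of $V=[n]$.

1. Each pair $uv$ meeting $S$ receives an independent weight $W^0_{uv}\in[0,1]$. Its mean is at least $p$ if $u,v\in S$, and at most $q$ otherwise.
2. An unbounded adversary sees $S$ and $W^0$, and outputs symmetric weights $W_{uv}\in[0,1]$. It may raise weights inside $S$, lower weights between $S$ and $V\setminus S$, and choose all other weights arbitrarily.

The **Feige–Kilian model** $\mathrm{FK}(n,k,q)$ [FK] is the case where $p=1$, the cut weights $W^0$ are Bernoulli$(q)$, and $W$ is a graph. The adversary can plant about $n/k$ copies of the cluster, so the goal is to output a short list containing $S$.

### Previous results

Without an adversary, planted cliques of size $\Omega(\sqrt n)$ can be found in polynomial time [AKS], and this is conjectured to be optimal. Feige [Fei] asked whether the same size can be reached in $\mathrm{FK}(n,k,1/2)$. The known results, up to constant factors in $k$, are as follows.

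| Work | Clique size | Time | Allows cut deletions |
|---|---|---|---|
| Feige, Kilian [FK] | $n$ | polynomial | yes |
| Charikar, Steinhardt, Valiant [CSV] | $n^{2/3}\log^{1/3}n$ | polynomial | no |
| McKenzie, Mehta, Trevisan [MMT] | $n^{2/3}$ | polynomial | yes |
| Buhai, Kothari, Steurer [BKS] | $n^{1/2+\varepsilon}$ | $n^{O(1/\varepsilon)}$ | yes |
| Błasiok, Buhai, Kothari, Steurer [BBKS] | $\sqrt n\log^2n$ | polynomial | no |
| Guruswami, Wang [GW] | $\sqrt{n\log n}$ | polynomial | no |

With deletions and $k=\sqrt n\,\mathrm{polylog}\,n$, the best running time was $n^{O(\log n/\log\log n)}$. Low-degree lower bounds in [BKS] suggest that the certificates used there cannot give polynomial time. The authors of [BBKS] ask whether polynomial time is possible, or whether deletions create a computational–statistical gap.

Statistically, Steinhardt [Ste] proved that recovery from one random vertex of $S$ is impossible for $k=o(\sqrt n)$ and possible for $k=\omega(\sqrt{n\log n})$. He conjectured that $\sqrt{n\log n}$ is the threshold.

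### New results

Let $\log^{(j)}$ be the $j$-fold iterate of $x\mapsto\max(1,\log x)$. Let $\log^*n$ be the least $j$ with $\log^{(j)}n=1$.

**Theorem 1.** Fix $0<q<p\le 1$ and $\varepsilon>0$. There are a constant $C$ and a randomized algorithm with the following property for all large $n$ and all $1\le j\le\log^*n$. Suppose
$$k\ge\varepsilon\sqrt{n\log^{(j)}n}.$$
Given $W$ and $j$, the algorithm runs in time $n^{Cj}$ and outputs a list of sets that contains $S$ with probability at least $1-n^{-3}$. Any two sets in the list share at most $C\log n$ vertices.

Every fixed $j$ gives polynomial time. The case $j=1$ answers the question of [BBKS], and $j=2$ improves on [GW] even without deletions. Taking $j=\log^*n$ gives time $n^{O(\log^*n)}$ for $k\ge\varepsilon\sqrt n$.

Small intersections force short lists. If $M$ sets of size $k$ have pairwise intersections at most $\ell$, then Cauchy–Schwarz gives $(Mk)^2/n\le Mk+M^2\ell$. Hence
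$$M\le\frac{n/k}{1-\ell n/k^2}\qquad\text{if }k^2>\ell n. \tag{1}$$
For $k=\omega(\sqrt{n\log n})$, the list in Theorem 1 therefore has at most $(1+o(1))n/k$ members of size at least $k$. For cliques we determine the threshold exactly.

**Theorem 2.** Fix $q,\varepsilon\in(0,1)$ and put $k_*=\sqrt{\tfrac12n\log_{1/q}n}$. The following hold in $\mathrm{FK}(n,k,q)$.

**(a)** If $k\ge(1+\varepsilon)k_*$, a polynomial-time algorithm outputs at most $(1+1/\varepsilon)n/k$ cliques, which include $S$ with probability $1-o(1)$. If $k/k_*\to\infty$, the list has size at most $(1+o(1))n/k$, and a uniformly random vertex of $S$ identifies $S$ with probability $1-o(1)$.

**(b)** If $n^{1/3}\le k\le(1-\varepsilon)k_*$, there are $\delta=\delta(q,\varepsilon)>0$ and an adversary against which every estimator outputting at most $n^{1+\delta}/k$ sets includes $S$ with probability $o(1)$. Moreover, every estimator $\hat S$ that is also given a uniformly random vertex of $S$ has $\mathbb E\big[|S\cap\hat S|/|S\cup\hat S|\big]=o(1)$.

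Thus list recovery with $O(n/k)$ candidates has no computational–statistical gap in the Feige–Kilian model, even in the leading constant.

**What is not proved.** At $k=\Theta(\sqrt n)$ our running time is slightly superpolynomial, so Feige's question is settled only up to the $\log^*n$ in the exponent. Theorem 2(b) proves Steinhardt's conjectured lower bound in the Feige–Kilian model. His own formulation forbids deletions and is not covered. We treat only fixed $p,q$, and the exponent $C$ is large.

### The idea

The algorithm gives every constant-length tuple $T$ of vertices a vector $f_T$ that equals $1$ on the common neighborhood of $T$. The vectors are chosen one at a time, by linear programming, to have few large inner products with earlier vectors.

Tuples inside $S$ cannot avoid correlating with each other, because their vectors are nearly all ones on $S$. They can avoid correlating with almost all other tuples, because one feasible choice is a pseudorandom vector built from the cut *before* the deletions. So the tuples that correlate with a typical $T\subset S$ are unusually often inside $S$. From them we extract a vertex set enriched in $S$, and we repeat.

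Products of adjacency rows, and the use of pseudorandomness that is never certified, come from [BBKS]. Limits on negatively correlated vectors appear in [BKS]. Free entries on non-edges are familiar from the theta function [FKr]. Iterated enrichment appears for fully random graphs in [DGP, HWX], and pruning by intersections in [Ste, BKS]. The main new ingredients are the sequential choice of vectors and the uniform tail bound of Lemma 4.

## 2. Preliminaries

Throughout, $n$ is sufficiently large. In Sections 2–5 we assume $k\ge\varepsilon\sqrt n$. Put
$$\gamma=p-q,\qquad \theta=\tfrac{p+q}2,\qquad p'=p-\tfrac\gamma8,\qquad q'=q+\tfrac\gamma8,\qquad \delta_h=e^{-h\gamma^2/4}.$$
We use the following consequence of the Hoeffding–Azuma inequality. If $h$ variables in $[0,1]$ each have conditional mean at most $q'$ given the earlier ones, their sum reaches $\theta h$ with probability at most $\delta_h$. If the conditional means are at least $p'$, the sum is below $\theta h$ with probability at most $\delta_h$.

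**Reduction to graphs.** The algorithm draws independent uniform $\zeta_{uv}\in[0,1]$ and forms the graph $G_{uv}=\mathbf 1[\zeta_{uv}<W_{uv}]$, with $G_{vv}=0$. The variables $\mathbf 1[\zeta_{uv}<W^0_{uv}]$ are independent. By independently lowering them inside $S$ and raising them on the cut, we obtain independent Bernoulli variables $a_{uv}$ such that

- inside $S$, $a_{uv}$ has mean $p$ and $G_{uv}\ge a_{uv}$;
- on the cut, $a_{uv}$ has mean $q$ and $G_{uv}\le a_{uv}$.

Let $e(A,A')=\sum_{u\in A,v\in A'}G_{uv}$ and $\ell_0=\lceil1024\gamma^{-2}\log n\rceil$.

**Lemma 3.** With probability at least $1-n^{-5}$, the following hold.

1. Every vertex of $S$ has at least $p'k$ neighbors in $S$. Every other vertex has at most $q'k$.
2. Let $A\subseteq S$ and $|A|,|A'|\ge\ell_0$. If $A'\subseteq S$, then $e(A,A')\ge p'|A||A'|$. If $A'\cap S=\emptyset$, then $e(A,A')\le q'|A||A'|$.

*Proof.* It suffices to prove both statements for $a$. The first follows from Hoeffding's inequality and a union bound.

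In the second, each variable occurs at most twice in the sum. The diagonal changes the mean by at most $\min(|A|,|A'|)\le\gamma|A||A'|/16$. A further deviation of $\gamma|A||A'|/16$ in the relevant direction has probability at most
$$e^{-\gamma^2|A||A'|/256}\le n^{-2(|A|+|A'|)}.$$
A union bound finishes the proof. ∎

Let $Y\subseteq S$ with $|Y|\ge\ell_0$. Call a vertex *exceptional for $Y$* if it lies in $S$ and has fewer than $p'|Y|$ neighbors in $Y$, or lies outside $S$ and has more than $q'|Y|$. By Lemma 3(2), there are fewer than $\ell_0$ exceptional vertices of each kind.

For a tuple or nonempty set $B=(v_1,\dots,v_h)$, define
$$N(B)=\Big\{v\in V:\ \sum_{i}G_{v_iv}\ge\theta h\Big\}.$$
Fix a positive integer $b$ with $(1500b+1)\delta_b\le1/100$, and set
$$r=1500b,\qquad R=(r+1)b,\qquad D=18b+1,\qquad \eta=n^{-r/9}.$$

## 3. A tail bound in every direction

Let $B$ be a $b$-tuple of distinct vertices of $S$, and let $v\notin S$. The indicator $\chi_B(v)=\mathbf 1[\sum_{u\in B}a_{uv}\ge\theta b]$ has mean $\mu\le\delta_b$. Put
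$$\xi_B(v)=\frac{\chi_B(v)-\mu}{1-\mu}.$$
Then $\xi_B(v)$ lies in $[-1,1]$, has mean zero, and equals $1$ whenever $v\in N(B)$.

Let $\Omega$ be the set of $rb$-tuples of distinct vertices of $S$, written in blocks as $\omega=(B_1,\dots,B_r)$. Define
$$F_v(\omega)=\prod_{i=1}^r\xi_{B_i}(v).$$
The random functions $F_v$, for $v\notin S$, are independent. We write $\mathbb E_\omega$ for the average over $\Omega$.

**Lemma 4.** With probability at least $1-n^{-6}$, the following holds for all integers $m,t\ge1$ and all $g\in[-1,1]^{V\setminus S}$ with at most $m$ nonzero entries:
$$\mathbb E_\omega\Big(\sum_vg_vF_v(\omega)-t\Big)_+\le7\sqrt m\,e^{-t^2/(50m)}+2n\eta. \tag{2}$$

In particular, $g$ may depend on $a$ in any way.

*Proof.* **Step 1: one column.** Fix $h:\Omega\to[0,1]$. If some block of $\omega$ is disjoint from $\omega'$, then $\mathbb E_a[F_v(\omega)F_v(\omega')]=0$. For independent uniform $\omega,\omega'$, every block of $\omega$ meets $\omega'$ with probability at most $(rb^2/k)^r\le n^{-r/3}$. So $\mathbb E_\omega hF_v$ has second moment at most $n^{-r/3}$, and
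$$\Pr\big[\,|\mathbb E_\omega hF_v|>\eta\,\big]\le n^{-r/9}\le n^{-20}. \tag{3}$$

**Step 2: half of any set of columns.** Fix a nonempty $J\subseteq V\setminus S$, signs $g\in\{\pm1\}^J$, and $\tau>0$. With independent uniform signs $\epsilon_i$, let
$$\Phi_i(z)=\mathbb E(z+\epsilon_1+\dots+\epsilon_i-\tau)_+.$$
These functions are convex, nondecreasing and $1$-Lipschitz. For $y\in[-1,1]$, convexity gives
$$\Phi_{i-1}(z+y)\le\Phi_i(z)+y\,h_i(z),\qquad h_i(z)=\frac{\Phi_{i-1}(z+1)-\Phi_{i-1}(z-1)}2\in[0,1].$$

Process $J$ in increasing order, maintaining a function $Z:\Omega\to\mathbb R$ that starts at zero. Suppose $i$ vertices remain and $v$ is the next one. If $|\mathbb E_\omega h_i(Z)F_v|\le\eta$, add $g_vF_v$ to $Z$. Otherwise skip $v$. In both cases,
$$\mathbb E_\omega\Phi_{i-1}(Z_{\rm new})\le\mathbb E_\omega\Phi_i(Z)+\eta.$$
Let $J'$ be the set of skipped vertices. Summing these inequalities and integrating Hoeffding's tail bound gives
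$$\mathbb E_\omega\Big(\sum_{v\in J\setminus J'}g_vF_v-\tau\Big)_+\le\Phi_{|J|}(0)+|J|\eta\le2\sqrt{|J|}\,e^{-\tau^2/(2|J|)}+|J|\eta. \tag{4}$$

At each step $Z$ depends only on earlier columns. By (3), $\Pr[|J'|>|J|/2]\le2^{|J|}n^{-10|J|}$.

Take a union bound over all $J$, all signs, and all thresholds $\tau=\frac15(\frac45)^it$ with integers $1\le t\le n$ and $0\le i\le\log_2n$. Then $|J'|\le|J|/2$ for all these choices, except with probability at most
$$n^2\sum_{m\ge1}(2n)^m2^mn^{-10m}\le n^{-6}.$$

**Step 3: recursion.** Assume this event. Inequality (2) is trivial for $t>n$. Its left side is convex in $g$, so we may assume that $g$ is a sign vector on a set $J_0$ of size at most $m$.

While $J_i\neq\emptyset$, apply (4) to $J_i$ with $\tau_i=\frac15(\frac45)^it$, and let $J_{i+1}$ be the skipped set. Then
$$|J_i|\le2^{-i}m,\qquad \sum_i\tau_i\le t,\qquad \frac{\tau_i^2}{2|J_i|}\ge \frac{t^2}{50m}.$$
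Since $(\cdot)_+$ is subadditive and $2\sum_{i\ge0}2^{-i/2}<7$, summing (4) gives (2). ∎

For Sections 4 and 5, fix an outcome satisfying Lemmas 3 and 4. All remaining probabilities in those sections refer to the algorithm's further choices.

## 4. The enrichment step

Let $\mathcal L$ be the set of powers of two in $[1,2n]$. Define the convex piecewise linear function
$$\psi(z)=\sum_{L\in\mathcal L}L^{4D}(z-2L)_+.$$

**Procedure Shrink$(U)$**, for a nonempty $U\subseteq V$ with $m=|U|$.

1. Choose $t\in\mathcal L$ uniformly.
2. Write each $T\in U^R$ as $(B_0,\dots,B_r)$, with blocks of length $b$. Let
$$\mathcal K_T=\Big\{f\in[-1,1]^U:\ f=0\text{ outside }N(B_0),\quad f=1\text{ on }U\cap\bigcap_{i=0}^rN(B_i)\Big\}.$$
Process the tuples in lexicographic order. For each $T$, solve
$$\operatorname{cost}(T)=\min_{f\in\mathcal K_T}\ m^{-R}\sum_{T'<T}\psi\big(\langle f,f_{T'}\rangle/t\big).$$
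Obtain $f_T\in\mathcal K_T$ by rounding the entries of a minimizer toward zero, to multiples of $1/n$.
3. Choose $T\in U^R$ and $L\in\mathcal L$ uniformly, and put
$$H_{T,L}=\{T'<T:\ \langle f_T,f_{T'}\rangle\ge4Lt\}.$$
For a tuple $P$ of length at most $R$, let $d(P)$ be the fraction of its extensions in $U^R$ that lie in $H_{T,L}$.
4. Choose $i\in\{0,\dots,R-1\}$, then $P\in U^i$ and $m'\in\mathcal L$, all uniformly. Return the $\min(m',m)$ vertices $v\in U$ with the largest values $d(Pv)$, breaking ties by index.

Step 2 solves $m^R$ linear programs of polynomial size, and the rounding keeps their bit lengths polynomial. So the procedure runs in polynomial time.

Rounding changes an inner product by at most $1\le t$. Each member of $H_{T,L}$ therefore contributes at least $L^{4D}$ to the optimal sum, and
$$|H_{T,L}|/m^R\le\operatorname{cost}(T)\,L^{-4D}. \tag{5}$$

For the analysis put $Y=U\cap S$, $s=|Y|$ and $\sigma=s/k$. Define the *quality* and *dilution* of $U$ by
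$$Q(U)=\sigma^Dk^2/m,\qquad x(U)=m/s.$$
The *gain* of a nonempty $U'\subseteq U$ is
$$\frac{Q(U')}{Q(U)}=\Big(\frac{|U'\cap Y|}{s}\Big)^D\frac m{|U'|}.$$
A set with gain at least $K$ has $x(U')\le x(U)/K$.

**Proposition 5.** There are constants $c\in(0,1)$ and $\Lambda\ge\max(3,1/c)$, depending only on $p,q$, with the following property. Suppose $Q=Q(U)\ge\Lambda$ and $x=x(U)\ge\Lambda$. Then, with probability at least $x^{-2R-4}/\log^4n$, Shrink$(U)$ returns a set with gain at least
$$\min(e^Q,x)^c\ge2.$$

*Proof.* Put $\lambda=s^2/m$. We have $1\le Q\le\sigma^{D-1}k$ and $\lambda=Q\sigma^{2-D}$. Consequently
$$\sigma^{-rb}\le n^{r/18},\qquad s\ge k^{17/18},\qquad\lambda\ge\max(Q,1/\sigma). \tag{6}$$
Suppose that step 1 chooses the power of two with $s/32<t\le s/16$. This fixes all the vectors $f_T$.

**Step 1: few vectors have much mass on $Y$.** We claim that all but a $2b/x$ fraction of $B\in U^b$ satisfy
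$$|N(B)\cap Y|\le s/50\le t. \tag{7}$$

Reveal $B=(v_1,\dots,v_b)$ in order. Let $\mathcal P_i$ be the partition of $Y$ by adjacency to $v_1,\dots,v_i$. Call $v_i$ *typical* if it lies outside $S$ and is not exceptional for any cell of $\mathcal P_{i-1}$ of size at least $\ell_0$. At each step at most $s+2^b\ell_0\le2s$ choices are atypical. So all entries are typical with probability at least $1-2b/x$.

Suppose they are, and choose $y\in Y$ uniformly. Let $X_i=G_{v_iy}$ if the cell of $y$ in $\mathcal P_{i-1}$ has size at least $\ell_0$, and let $X_i=0$ otherwise. Each $X_i$ has conditional mean at most $q'$ given that cell. Also, $X_i=G_{v_iy}$ for all $i$, except for at most $2^b\ell_0$ vertices $y$. Thus
$$|N(B)\cap Y|\le\delta_bs+2^b\ell_0\le s/50.$$

**Step 2: tuples inside $Y$ have small cost.** Let $\mathcal T$ be the set of tuples in $Y^R$ with distinct entries, so that $|\mathcal T|=(1-o(1))s^R$. For $T=(B_0,\omega)\in\mathcal T$, define
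$$f_T^*(v)=\begin{cases}\mathbf 1_{N(B_0)}(v),&v\in Y,\\ \mathbf 1_{N(B_0)}(v)\,F_v(\omega),&v\in U\setminus S.\end{cases}$$
This vector belongs to $\mathcal K_T$, because $\xi_B(v)=1$ for $v\in N(B)\setminus S$. Since $\psi\ge0$,
$$\operatorname{cost}(T)\le\mathbb E_{T'\in U^R}\,\psi\big(\langle f_T^*,f_{T'}\rangle/t\big). \tag{8}$$

Split $\langle f_T^*,f_{T'}\rangle/t=z_{\rm in}+z_{\rm out}$ into the contributions of $Y$ and $U\setminus S$. Then
$$(z_{\rm in}+z_{\rm out}-2L)_+\le(z_{\rm in}-L)_++(z_{\rm out}-L)_+.$$

We always have $z_{\rm in}\le32$. If the first block of $T'$ satisfies (7), then $z_{\rm in}\le1$. So the inside terms contribute $O(1/x)$ to (8).

For the outside terms, fix $T'$ and $B_0$. Then
$$tz_{\rm out}=\sum_{v\in U\setminus S}g_vF_v(\omega),\qquad g_v=\mathbf 1_{N(B_0)}(v)f_{T'}(v).$$
The vector $g$ does not vary with $\omega$, and it has at most $m$ nonzero entries. Apply Lemma 4 with threshold $Lt$. Using $|\Omega|\le k^{rb}$ and $\sqrt m/t\le32$, we get
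$$s^{-rb}\sum_{\omega\in\Omega\cap Y^{rb}}(z_{\rm out}-L)_+\le\sigma^{-rb}\Big(224\,e^{-L^2\lambda/51200}+2n\eta\Big).$$

Multiply by $L^{4D}$ and sum over $L\in\mathcal L$. By (6), the first term gives
$$O\big(\lambda^{rb}e^{-\lambda/51200}\big)=O(e^{-c_1Q}),\qquad c_1=10^{-5}.$$
The second gives $O(n^{r/18+4D+1-r/9})$, which is $O(1/n)$ by the choice of $r$ and $D$. Since $x\le n$, we conclude that
$$s^{-R}\sum_{T\in\mathcal T}\operatorname{cost}(T)\le C_1\big(1/x+e^{-c_1Q}\big)$$
for a constant $C_1$.

Put $\kappa=100C_1(1/x+e^{-c_1Q})$. By Markov's inequality, the set $\mathcal G=\{T\in\mathcal T:\operatorname{cost}(T)\le\kappa\}$ has size at least $0.98s^R$.

**Step 3: these tuples correlate with each other.** Let $y\in Y$ be non-exceptional for $Y$. For uniform $T\in Y^R$, we have $f_T(y)=1$ with probability at least $1-(r+1)\delta_b\ge0.99$. So $\bar f=\mathbb E_{T\in\mathcal G}f_T$ satisfies $\bar f(y)\ge0.97$, and hence $\|\bar f\|^2\ge0.94(s-\ell_0)$.

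The average of $\langle f_T,f_{T'}\rangle$ over pairs $T'<T$ in $\mathcal G$ is therefore at least
$$\|\bar f\|^2-m/|\mathcal G|\ge0.9s\ge14t.$$

For a uniformly random such pair, put $z=\langle f_T,f_{T'}\rangle/t$. Since $z\le n$,
$$z\le4+\sum_{L\in\mathcal L}4L\,\mathbf 1[z\ge4L].$$
Thus $\sum_L4L\Pr[z\ge4L]\ge10$. As $\sum_L4/L\le8$, some $L\in\mathcal L$ has $\Pr[z\ge4L]\ge L^{-2}$. Fix this $L$. It satisfies $L\le m/(4t)\le8x$.

At least $0.4s^{2R}/L^2$ pairs in $\mathcal G$ have $T'\in H_{T,L}$. By averaging and (5), at least $s^R/(5L^2)$ tuples $T\in\mathcal G$ satisfy
$$\frac{|H_{T,L}\cap Y^R|}{s^R}\ge\frac1{5L^2},\qquad\frac{|H_{T,L}|}{m^R}\le\frac\kappa{L^{4D}}. \tag{9}$$

**Step 4: from tuples to vertices.** Fix $T$ satisfying (9). Define $K$ and $\beta$ by
$$\beta=2(2K)^{1/(2D)},\qquad\beta^R\kappa^{1/(2D)}=\tfrac1{10}.$$
Then $K$ is a positive constant times $\kappa^{-1/R}$. Call a tuple $P$ of length less than $R$ *successful* if, for some $m'$, step 4 of the procedure returns a set of gain at least $K$ from $P$.

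Suppose $P$ is unsuccessful and $d(P)>0$. For $w>0$, the set
$$X_w=\{v\in U:d(Pv)\ge w^{2D}d(P)\}$$
has size at most $m/w^{2D}$, by Markov's inequality. If it is nonempty, it lies in a possible output of size at most $2|X_w|$. That output has gain below $K$, so
$$|X_w\cap Y|/s\le(2K)^{1/D}w^{-2}.$$
Integrating the minimum of this bound and $1$ over $w>0$ gives
$$\mathbb E_{v\in Y}\,d(Pv)^{1/(2D)}\le\beta\,d(P)^{1/(2D)}.$$
This inequality also holds when $d(P)=0$.

On full-length tuples, $d$ is the indicator of $H_{T,L}$. Applying the inequality $R$ times gives
$$\Pr_{T'\in Y^R}\big[T'\in H_{T,L}\text{ and no proper prefix of }T'\text{ is successful}\big]\le\beta^Rd(\emptyset)^{1/(2D)}\le\frac1{10L^2}.$$
By (9), at least a $1/(10L^2)$ fraction of $Y^R$ has a successful proper prefix, possibly the empty one.

The tuple $P$ chosen by the procedure is distributed as a random proper prefix of a uniform element of $U^R$. So the procedure achieves gain at least $K$ with probability at least
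$$\frac1{R|\mathcal L|^3}\cdot\frac{x^{-R}}{5L^2}\cdot\frac{x^{-R}}{10L^2}\ge\frac{x^{-2R-4}}{\log^4n}.$$

Finally, $K=\Omega\big(\min(x,e^{c_1Q})^{1/R}\big)$. Take $c=c_1/(2R)$, and then take $\Lambda$ sufficiently large. ∎

## 5. Proof of Theorem 1

Choose a constant $b_0$ with $\delta_{b_0}\le\min(1/8,\,2^{-D-3}\varepsilon^2/\Lambda)$. Choose $b_1=O(\log n)$ with $\delta_{b_1}\le1/(2n)$. One *trial* consists of the following steps, where operations on an empty set are skipped.

1. Choose $B\in V^{b_0}$ uniformly and set $U_0=N(B)$.
2. Set $U_{i+1}=\mathrm{Shrink}(U_i)$ for $0\le i<\lceil\log_2n\rceil$.
3. For each $U_i$, choose $B\in U_i^{b_1}$ uniformly and output the candidate $N(N(B))$.

We show that a trial outputs $S$ with probability at least $n^{-O(j)}$.

**The start.** With probability at least $n^{-b_0}$, the first tuple lies in $S^{b_0}$. Condition on this. By Lemma 3(1) and Markov's inequality, with probability at least $1/2$ we have
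$$|U_0\cap S|\ge k/2,\qquad |U_0\setminus S|\le4\delta_{b_0}n.$$
In that case
$$Q(U_0)\ge2^{-D-1}\min\Big(\frac{k^2}{4\delta_{b_0}n},\,k\Big)\ge\Lambda\log^{(j)}n.$$

**The iteration.** Consider any run in which each call achieves the gain of Proposition 5 until $x<\Lambda$. Along it, $Q$ increases and $x$ at least halves at each call. So it needs at most $\log_2n$ calls. The calls are of two types.

- *Calls with $e^Q<x$.* The new quality $Q'$ satisfies $cQ'\ge cQe^{cQ}\ge e^{cQ}$. Initially $cQ\ge\log^{(j)}n$. After $j-1$ such calls we have $Q\ge\log n$, so no more occur.
- *Calls with $e^Q\ge x$.* The new dilution is at most $x^{1-c}$. There are $O(\log\log n)$ such calls, and the product of their dilutions is at most $n^{\sum_{i\ge0}(1-c)^i}=n^{1/c}$.

Along every such run, the product of the probability bounds from Proposition 5 is thus at least
$$n^{-(2R+4)(j-1+1/c)}(\log n)^{-O(j+\log\log n)}=n^{-O(j)}.$$
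By backward induction on the calls, with at least this probability we reach a set $U$ with $Q(U)\ge\Lambda$ and $x(U)<\Lambda$.

**The finish.** For this $U$, the set $Y=U\cap S$ has size at least $k^{17/18}$, as in (6). The tuple $B\in U^{b_1}$ lies in $Y^{b_1}$ with probability at least $\Lambda^{-b_1}=n^{-O(1)}$.

Condition on this. With probability at least $1/2$, the set $N(B)$ agrees with $S$ on every vertex that is not exceptional for $Y$. Then $|N(B)\triangle S|\le2\ell_0$, and Lemma 3(1) gives $N(N(B))=S$.

Running $n^{O(j)}$ independent trials therefore produces $S$ with probability at least $1-e^{-n}$.

**Pruning.** Consider every ordered pair of distinct candidates $X,X'$ with $|X|\le|X'|$ and $|X\cap X'|\ge\ell_0$. Put $I=X\cap X'$ and $A=X'\setminus X$, which is nonempty. If $e(I,A)\ge\theta|I||A|$, mark $X$. Otherwise mark $X'$. After examining all pairs, delete the marked sets. The survivors have pairwise intersections smaller than $\ell_0$.

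It remains to check that $S$ is never marked. Suppose $S\in\{X,X'\}$.

- If $|A|\ge\ell_0$, Lemma 3(2) shows that the density between $I$ and $A$ is below $\theta$ when $X=S$, and above $\theta$ when $X'=S$.
- If $|A|<\ell_0$, then $I$ contains all but at most $\ell_0$ vertices of $S$. Lemma 3(1) gives the same conclusions.

In each case the other set is marked. The total failure probability is at most $n^{-5}+n^{-6}+e^{-n}\le n^{-3}$. ∎

## 6. Proof of Theorem 2

Put $\ell_*=\frac12\log_{1/q}n$, so that $k_*^2=n\ell_*$.

### The upper bound

Apply Theorem 1 with $p=1$ and $j=1$, and keep only the $k$-cliques in the list. Let $\ell=\lceil(1+\varepsilon)\ell_*\rceil$. Delete every clique that meets another one in at least $\ell$ vertices.

We check that $S$ survives. A $k$-clique $X\ne S$ contains a vertex outside $S$. So Lemma 3(1) gives $|X\setminus S|\ge h:=\lceil(1-\theta)k\rceil$. If also $|X\cap S|\ge\ell$, the random cut contains a complete $\ell\times h$ bipartite graph. Since $nq^\ell\le n^{(1-\varepsilon)/2}$, this has probability at most
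$$n^\ell(enq^\ell/h)^h=o(1).$$

The surviving cliques have pairwise intersections below $(1+\varepsilon)\ell_*$. Both bounds on the list size now follow from (1). If $k/k_*\to\infty$, the other cliques cover only $O(\ell n/k)=o(k)$ vertices of $S$. So a random vertex of $S$ identifies it with probability $1-o(1)$. This proves (a).

### A coupling lemma

For the lower bound we follow Steinhardt's strategy of planting many interchangeable cliques. His cliques meet in at most one vertex. The next lemma lets us use intersections of logarithmic size.

**Lemma 6.** Let $\ell,\Delta\ge1$. Let $E_1,\dots,E_M$ be subsets of a finite set $S$, each of size at most $\ell$, with each element in at most $\Delta$ of them. Suppose $4\pi\ell\Delta\le q^\ell$. Then independent Bernoulli$(\pi)$ variables $X_1,\dots,X_M$ can be coupled with a set $A\subseteq S$, containing each element independently with probability $q$, so that $X_i=1$ implies $E_i\subseteq A$.

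*Proof.* Draw $A$, and then define the $X_i$ in order. Let
$$w_i=\Pr[E_i\subseteq A\mid X_1,\dots,X_{i-1}].$$
We show by induction that $w_i\ge q^\ell/2$. Given this, set $X_i=1$ with probability $\pi/w_i\le1/(2\ell\Delta)$ if $E_i\subseteq A$, and set $X_i=0$ otherwise. Then $X_i$ has conditional mean $\pi$ given $X_1,\dots,X_{i-1}$, as required.

For the induction, fix a history of positive probability, and let $\phi(A)$ be its likelihood given $A$. This is a product over $h<i$. If $X_h=1$, the factor is $(\pi/w_h)\mathbf 1[E_h\subseteq A]$, which is increasing in $A$. If $X_h=0$, the factor is
$$1-(\pi/w_h)\mathbf 1[E_h\subseteq A]\in\big[1-\tfrac1{2\ell\Delta},\,1\big].$$
Replacing $A$ by $A\cup E_i$ changes at most $\ell\Delta$ factors. So $\phi(A\cup E_i)\ge\phi(A)/2$, and
$$w_i=q^{|E_i|}\,\frac{\mathbb E\,\phi(A\cup E_i)}{\mathbb E\,\phi(A)}\ge q^\ell/2.\qquad∎$$

### The lower bound

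**Parameters.** Partition $V$ into $V_0,V_1,V_2$ with $|V_0|=n_0=\lceil(1-\varepsilon)n\rceil$ and $|V_2|=k$. Then $|V_1|\ge\varepsilon n/2$. Put
$$\pi=(k-k^{2/3})/n_0,\qquad\ell=\lceil(1-\varepsilon/2)\ell_*\rceil.$$
We have $n_0\pi^2\le(1-\varepsilon)\ell_*$. By the Chernoff bound, there is $c_0=c_0(q,\varepsilon)>0$ with
$$\Pr[\mathrm{Bin}(n_0,\pi^2)\ge\ell]\le n^{-c_0}. \tag{10}$$
Set
$$\alpha=\min(c_0/4,\ \varepsilon/8,\ 1/20),\qquad M=\lceil n^{1+\alpha}/k\rceil,\qquad d=M\pi=\Theta(n^\alpha).$$

**A symmetric graph.** Give each vertex each label $i\in[M]$ independently, with probability $\pi$ on $V_0$, probability $1/M$ on $V_1$, and probability $0$ on $V_2$. Let $A_i$ be the set of vertices of $V_0$ with label $i$. Let $P_i$ be the set of vertices of $V_1$ whose only label is $i$. Let $Z$ be the union of all intersections $A_i\cap A_{i'}$, $i\ne i'$, that have more than $\ell$ elements.

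Call $i$ *active* if $|A_i|\le k\le|A_i\setminus Z|+|P_i|$. For active $i$, form a $k$-set $S_i$ by padding $A_i\setminus Z$ with the first vertices of $P_i$. Let $G$ be the union of the cliques on the active sets $S_i$.

These sets have pairwise intersections at most $\ell$, so they are distinct. The construction is symmetric under permutations of the labels.

**Label 1 is active with probability $1-o(1)$.** By Chebyshev's inequality, with probability $1-o(1)$ we have
$$k-2k^{2/3}\le|A_1|\le k,\qquad |P_1|=\Omega(kn^{-\alpha}).$$
Given $v\in A_1$, the expected number of pairs of labels at $v$ is at most $d+d^2$. So (10) gives
$$\mathbb E|A_1\cap Z|\le k(d+d^2)n^{-c_0}=O(kn^{-2\alpha}).$$
Also $k^{2/3}=o(kn^{-\alpha})$, because $k\ge n^{1/3}$. The claim follows from Markov's inequality.

**The clique $S_1$ cannot be estimated.** The following bounds hold for all randomized estimators. In particular they hold for estimators that first relabel the vertices at random.

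By symmetry, a list of at most $n^{1+\alpha/2}/k$ sets computed from $G$ contains an active $S_1$ with probability at most $n^{-\alpha/2}$.

For the second assertion of (b), let $h_v$ be the number of active cliques containing $v$. Then $\mathbb Eh_v^2=O(d^2)$. For any set $X$, Bonferroni's inequality gives $\sum_{i:v\in S_i}|S_i\cap X|\le|X|+h_v^2\ell$. Since $|S_i\cup X|\ge\max(k,|X|)$,
$$\sum_{i:v\in S_i}\frac{|S_i\cap X|}{|S_i\cup X|}\le1+\frac{h_v^2\ell}k.$$
The right side has expectation $1+o(1)$. Take $X=\hat S(G,v)$, sum over $v$, and use the symmetry of the labels. For $v$ uniform in $S_1$, the expected overlap ratio with $S_1$, counted as zero if label 1 is inactive, is at most $2n/(Mk)=o(1)$.

**A Feige–Kilian adversary can produce this graph.** Condition on $A_1$ and on the labels of its vertices. With probability $1-o(1)$, we have $|A_1|\le k$ and each vertex of $A_1$ has at most $2d$ further labels. Assume this. Let $S$ consist of $A_1$ and the first $k-|A_1|$ vertices of $V_2$. Put
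$$E_i=A_1\cap A_i,\qquad\mathcal I=\{i\ne1:|E_i|\le\ell\}.$$

The vertices outside $S$ still receive the labels in $\mathcal I$ independently, each with probability $\pi$, $1/M\le\pi$, or $0$. Moreover,
$$8\pi\ell d\le n^{-1/2+\alpha+o(1)}\le qn^{-1/2+\varepsilon/4}\le q^\ell.$$
Apply Lemma 6 independently for each $v\notin S$, with $\Delta=2d$. This gives independent Bernoulli$(q)$ variables $a_{uv}$ on the cut of $S$ such that
$$a_{uv}=1\quad\text{whenever }i\in\mathcal I,\ u\in E_i,\text{ and }v\text{ has label }i. \tag{11}$$

Suppose label 1 is active. The vertices of $S\setminus S_1$ lie in $Z\cup V_2$, so they are isolated in $G$. The vertices of $S_1\setminus S$ lie in $P_1$, so they belong to no other planted clique. Swap these two sets of equal size, and call the resulting graph $G'$. Then $(G',S)$ is isomorphic to $(G,S_1)$.

Every edge of $G'$ leaving $S$ joins some $u\in S_1\cap S_i$ to some $v\in S_i\setminus S_1$, with $i\ne1$. Here $u\in E_i\setminus Z$, so $i\in\mathcal I$. Also $v$ has label $i$. By (11), $a_{uv}=1$. Thus $G'$ is a legal adversarial modification of the clique $S$ with random cut $a$.

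If the assumption on $A_1$ fails, take $S=V_2$ with an independent cut. In that case, and also when label 1 is inactive, let $G'$ consist of the clique on $S$ alone.

Finally, relabel the vertices by a uniform permutation. Now $S$ is uniform and, given $S$, its cut $a$ is independent Bernoulli$(q)$. The adversary, on seeing $(S,a)$, samples $G'$ from its conditional distribution. The resulting instance is within total variation distance $o(1)$ of a uniformly relabeled $(G,S_1)$. This proves (b) with $\delta=\alpha/2$. ∎

## References

- [AKS] N. Alon, M. Krivelevich, B. Sudakov. Finding a large hidden clique in a random graph. *Random Structures & Algorithms*, 1998.
- [BBKS] J. Błasiok, R.-D. Buhai, P. Kothari, D. Steurer. Semirandom planted clique and the restricted isometry property. FOCS 2024; arXiv:2404.14159.
- [BKS] R.-D. Buhai, P. Kothari, D. Steurer. Algorithms approaching the threshold for semi-random planted clique. STOC 2023; arXiv:2212.05619.
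- [CSV] M. Charikar, J. Steinhardt, G. Valiant. Learning from untrusted data. STOC 2017.
- [DGP] Y. Dekel, O. Gurel-Gurevich, Y. Peres. Finding hidden cliques in linear time with high probability. *Combinatorics, Probability and Computing*, 2014.
- [Fei] U. Feige. Introduction to semirandom models. In *Beyond the Worst-Case Analysis of Algorithms*, Cambridge University Press, 2021.
- [FK] U. Feige, J. Kilian. Heuristics for semirandom graph problems. *Journal of Computer and System Sciences* 63, 2001.
- [FKr] U. Feige, R. Krauthgamer. Finding and certifying a large hidden clique in a semirandom graph. *Random Structures & Algorithms* 16, 2000.
- [GW] V. Guruswami, H.-P. Wang. Semirandom planted clique via 1-norm isometry property. IPCO 2025; arXiv:2506.17916.
- [HWX] B. Hajek, Y. Wu, J. Xu. Recovering a hidden community beyond the Kesten–Stigum threshold in $O(|E|\log^*|V|)$ time. arXiv:1510.02786.
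- [MMT] T. McKenzie, H. Mehta, L. Trevisan. A new algorithm for the robust semi-random independent set problem. SODA 2020; arXiv:1808.03633.
- [PA] A. Pirinen, B. Ames. Exact clustering of weighted graphs via semidefinite programming. arXiv:1603.05296.
- [Ste] J. Steinhardt. Does robustness imply tractability? A lower bound for planted clique in the semi-random model. arXiv:1704.05120.
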